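\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Cay}{Cay}
\DeclareMathOperator{\back}{back}
\newcommand{\C}{\mathcal{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\nest}{\sqsubseteq}

\begin{document}

\title{Word geodesics in the mapping class group that do not backtrack}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct finite generating sets of the mapping class group for which every word geodesic projects to a reparametrized quasi-geodesic, both in the curve graph of the surface and in the curve graph of every non-annular subsurface. Rafi and Verberne had found a generating set for which this fails. For our generating sets, subsurface subgroups and multicurve stabilizers are quasi-convex.
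\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a surface of genus $g$ with $p$ punctures, where $3g-3+p\ge2$. Masur and Minsky \cite{MM00} estimated word length in $\Mod(S)$, up to a multiplicative error, using hierarchy paths. These paths do not backtrack in any curve graph, but they are only quasi-geodesics. Since $\Mod(S)$ contains flats, they say little about where the true geodesics go.

In Teichm\"uller space, true geodesics behave well. The shadow of a Teichm\"uller geodesic is a reparametrized quasi-geodesic in the curve graph of $S$ \cite{MM99} and in those of its subsurfaces \cite{Raf14}. Lenzhen, Rafi and Tao \cite{LRT15} proved the first statement for the Thurston metric; see \cite{LMRT24} for subsurfaces. Word metrics can be different. Rafi and Verberne \cite{RV21} found a generating set of the pure mapping class group of the five-times punctured sphere with geodesics whose shadows travel arbitrarily far and then return to their starting point.

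Their example leaves open whether the fault lies with the generating set or with the group. Is there any word metric whose geodesics have quasi-geodesic shadows? We show that there is, for every surface.

\begin{theorem}\label{Thm:Main}
Let $G$ be a subgroup of finite index in $\Mod(S)$. Every finite subset of $G\setminus\{1\}$ is contained in a finite generating set $\A$ with the following property. There is a constant $K$ such that the shadow of every geodesic of $\Cay(G,\A)$ to the curve graph of $S$ is a reparametrized $K$--quasi-geodesic.
\end{theorem}

The same geodesics are efficient in subsurfaces.

\begin{theorem}\label{Thm:Sub}
The set $\A$ and the constant $K$ can be chosen so that the following also hold for every geodesic of $\Cay(G,\A)$, with endpoints $x$ and $y$.
\begin{enumerate}
\item Its shadow to the curve graph of any non-annular subsurface is a reparametrized $K$--quasi-geodesic.
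\item Let $U$ be an annulus, and suppose that $d_V(x,y)\le T$ for every non-annular subsurface $V$ having the core of $U$ as a boundary curve. Then the shadow to the curve graph of $U$ is a reparametrized quasi-geodesic, with constant depending only on $\A$ and $T$.
\end{enumerate}
\end{theorem}

The geodesics of Rafi and Verberne join two powers of a Dehn twist and leave every neighborhood of the stabilizer of the twisting curve. This cannot happen for $\A$.

\begin{corollary}\label{Cor:Convex}
Let $L$ be the stabilizer in $G$ of a multicurve, or the group of elements of $G$ supported in a connected subsurface. Then every geodesic of $\Cay(G,\A)$ with endpoints in $L$ stays in a fixed neighborhood of $L$.
\end{corollary}

To our knowledge, the conclusion of Theorem~\ref{Thm:Main} was not known for any generating set of any of these groups. It was known for special quasi-geodesics, such as hierarchy paths and train track splitting sequences \cite{MMS12}. Exact information about geodesics exists in some other models. Strata of the flip graph are convex \cite{DP19}, and $\Mod(S)$ carries a coarsely injective metric \cite{HHP23}, but neither is a word metric. For word metrics, Calvez and Wiest \cite{CW24} control geodesics along Morse axes in braid groups modulo center, with the Garside generators, and Ding and Yang \cite{DY26} obtain sublinear tracking in acylindrically hyperbolic groups. Our theorems control all geodesics with a bounded error, including those that run through product regions.

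Our generating sets are large and not explicit, and we claim nothing about the standard ones. We also do not know whether the hypothesis in Theorem~\ref{Thm:Sub}(2) can be removed.

\subsection*{Outline of the proof}

Our argument resembles the scheme of \cite{LRT15}, whose terminology we borrow. There, being close to the stretched lamination for a long distance is not a property that lasts. It does last once it holds in a topological sense as well, and the curve is then called horizontal. This persistence gives every curve a balanced time, which ties the geodesic to the curve graph.

In Section~\ref{Sec:Words} we define a metric on $\Mod(S)$ by induction on complexity. A word consists of generators and of mapping classes supported in subsurfaces. Each letter costs a large fee, plus its length in its own subsurface. A long letter may be cancelled by its neighbors. In Section~\ref{Sec:Horizontal} we call a letter \emph{horizontal} if it is long in the curve graph of its own support, and we show that the effect of such a letter persists (Theorem~\ref{Thm:Persist}).

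In Section~\ref{Sec:Shadow} we give each horizontal letter a balanced time on a geodesic of the curve graph, and we sort the letters by these times. This straightens a word of bounded size at a bounded \emph{additive} cost. If the fee exceeds that cost, then geodesics are straight already. Section~\ref{Sec:Sub} treats subsurfaces. The resulting metric comes from a graph with several orbits of vertices. In Section~\ref{Sec:Cayley} we glue these orbits together along long generic segments and obtain a Cayley graph with the same behavior.

\subsection*{Attribution}

The scheme of \cite{LRT15} itself goes back to \cite{MM99,BF14}. Our nested words imitate the hierarchies of \cite{MM00}. The proof of Theorem~\ref{Thm:Persist} is the ping-pong argument of Clay, Leininger and Mangahas \cite{CLM12}. Section~\ref{Sec:Cayley} combines classical small cancellation with the projection axioms of Bestvina, Bromberg and Fujiwara \cite{BBF15}.

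\section{Background}

\subsection{Notation}

Several estimates are proved by contradiction, along a sequence of examples. We suppress the index of the sequence and pass to subsequences freely. A quantity is $O(1)$ if it is bounded along the sequence, and an object is \emph{constant} if it does not vary along it.

The \emph{excess} of a path is its length minus the distance between its endpoints. A point $z$ is \emph{$c$--between} $x$ and $y$ if $d(x,z)+d(z,y)\le d(x,y)+c$.

\subsection{Surfaces and domains}

A \emph{surface} $F$ is connected and oriented, with genus $g$, $p$ punctures and $b$ parametrized boundary circles. We require that $\xi(F)=3g-3+p+b\ge1$, or that $F$ is a compact annulus, in which case $\xi(F)=0$. Let $M(F)$ be the group of isotopy classes of orientation preserving homeomorphisms that respect the parametrizations. They may permute the punctures and the boundary circles. Let $P(F)$ be the finite index subgroup that fixes $\partial F$ pointwise. Thus $M(S)=P(S)=\Mod(S)$.

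A \emph{curve} is an essential simple closed curve that is not parallel to a puncture or to $\partial F$. A \emph{domain} is the isotopy class of a subsurface $D\subset F$ that is a surface in the above sense, and none of whose boundary circles bounds a disk or a once-punctured disk. It is \emph{proper} if $D\neq F$, and \emph{peripheral} if it is an annulus parallel to $\partial F$. We write $\partial D$ for the multicurve formed by its boundary circles. A multicurve \emph{cuts} $D$ if it cannot be isotoped off $D$.

We write $D'\nest D$ if $D'$ can be isotoped into $D$. This includes the annuli around the boundary circles of $D$. Two domains are \emph{nested} if one is $\nest$ the other, and \emph{disjoint} if they are not nested and can be made disjoint. Otherwise they \emph{overlap}, and the boundary of each cuts the other.

Fix one model for each homeomorphism type of surface. For each proper domain $D$, fix an orientation preserving homeomorphism $\iota_D$ from a model $F_D$ onto $D$. Extension by the identity gives a homomorphism $(\iota_D)_*\colon P(F_D)\to P(F)$, whose image we call $G_D$.

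The \emph{pieces} of a non-empty multicurve $\beta$ are the components of $F\setminus\beta$ of positive complexity, the annuli around the components of $\beta$, and the peripheral annuli. A domain not cut by $\beta$ is nested in a piece. The groups $G_R$ of distinct pieces $R$ commute, and they generate a subgroup $Q(\beta)$ of finite index in $\Stab(\beta)$.

\subsection{Curve graphs and projections}

The curve graph $\C(F)$ of a non-annular surface is Gromov hyperbolic \cite{MM99}. Fix a complete clean marking $\mu$ of $F$ and a curve $\alpha$ in its base. For a non-peripheral domain $U$, let $d_U$ denote the diameter of the union of the subsurface projections to $\C(U)$ \cite{MM00}. For $x,y\in M(F)$ we abbreviate $d_U(x\mu,y\mu)$ to $d_U(x,y)$. We use the following standard facts.

\begin{theorem}\label{Thm:Facts}
There is a constant $M$, depending only on $F$, such that the following hold. All domains are non-peripheral.
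\begin{enumerate}
\item[(a)] \cite{MM00,CR07} The projection of a multicurve has diameter at most $M$. If $\nu$ is a marking or a multicurve, then $d_U(\mu,\nu)$ is bounded over all $U$ cut by $\nu$. Conversely, for each $T$, only finitely many multicurves $\beta$ satisfy $d_U(\mu,\beta)\le T$ for all $U$ cut by $\beta$. If $F=S$, only finitely many $g$ satisfy $d_U(1,g)\le T$ for all $U$.
\item[(b)] \cite[Theorem 3.1]{MM00} If every vertex of a geodesic in $\C(F)$ cuts a proper domain $U$, then the projection of the geodesic to $\C(U)$ has diameter at most $M$.
\item[(c)] \cite{Beh06} If $U$ and $V$ overlap and $\nu$ is a marking, then $\min\{d_U(\partial V,\nu),d_V(\partial U,\nu)\}\le M$.
\item[(d)] \cite[Lemmas 4.5 and 4.10]{MM00} Any two curves are joined by a \emph{tight geodesic} $v_0,\dots,v_d$. This is a sequence of multicurves such that any choice of components is a geodesic and, for every domain $U$, the indices $j$ for which $v_j$ does not cut $U$ form an interval, possibly empty.
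\end{enumerate}
\end{theorem}

\subsection{Shadows}

The \emph{shadow} of $x\in M(F)$ to $\C(U)$ is the projection of $x\mu$. A sequence $z_0,\dots,z_n$ is a \emph{reparametrized $K$--quasi-geodesic} if there are indices $0=j_0<\dots<j_r=n$ such that each block $z_{j_k},\dots,z_{j_{k+1}}$ has diameter at most $K$, and $d(z_{j_k},z_{j_l})\ge|k-l|/K-K$. We measure backtracking by
\[
\back_U(x,z,y)=d_U(x,z)+d_U(z,y)-d_U(x,y).
\]

\begin{lemma}\label{Lem:Reparam}
Suppose that $d_U(z_j,z_{j+1})\le L$ for all $j$, and that $\back_U(z_0,z_i,z_j)\le B$ for all $i\le j$. Then the shadow of the sequence to $\C(U)$ is a reparametrized $K$--quasi-geodesic, where $K$ depends only on $L$ and $B$.
\end{lemma}

\begin{proof}
Let $f(j)=d_U(z_0,z_j)$. For $i\le j$, the distance $d_U(z_i,z_j)$ is within $B$ of $f(j)-f(i)$. Take $j_k$ to be the first index at which $f\ge k(L+1)$, and end the list with $n$.
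\end{proof}

\section{Weighted words}\label{Sec:Words}

We define a length function for each surface by induction on complexity. If $F$ is an annulus, the length of $u\in P(F)\cong\mathbb{Z}$ is its absolute value.

\begin{definition}
Let $F$ be non-annular. For a proper domain $D$ and $\phi\in G_D$, let
\[
|\phi|_D=\min\{|u| : u\in P(F_D),\ (\iota_D)_*u=\phi\}.
\]
Fix a finite symmetric generating set of $M(F)$, a finite set $\D_F$ representing the $M(F)$--orbits of proper domains, and an even integer $w_F>0$, the \emph{fee}. A \emph{letter} is either a generator, of \emph{weight} $0$, or an element $\phi\in G_D$ with a specified $D\in\D_F$, of weight $|\phi|_D$. A word with $n$ letters and total weight $W$ has \emph{cost} $w_Fn+W$. The length $|g|$ of $g\in M(F)$ is the least cost of a word representing $g$.
\end{definition}

We give $M(F)$ the metric $d(x,y)=|x^{-1}y|$. The \emph{vertices} of a word are the elements represented by its prefixes. The excess of a word for $g$ is its cost minus $|g|$. A subword has no more excess than the word, and a word of excess $0$ is \emph{optimal}. Let $\ell(g)$ be the distance from $\alpha$ to $g\alpha$ in $\C(F)$. Our first goal is the following.

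\begin{theorem}\label{Thm:Count}
The fees can be chosen so that for each non-annular $F$ there is a constant $K$ with the following property. A word for $g$ of excess at most $c$ has at most $K(\ell(g)+c+1)$ letters.
\end{theorem}

The proof is by induction on $\xi(F)$ and ends in Section~\ref{Sec:Shadow}. We begin with three lemmas.

\begin{lemma}\label{Lem:Compare}
Let $D$ and $D'$ be proper domains.
\begin{enumerate}
\item[(a)] For each orientation preserving embedding $\iota$ of $F_D$ onto $D$, the difference $|\iota_*u|_D-|u|$ is bounded above on $P(F_D)$. In particular, for each $h\in M(F)$, the difference $|h\phi h^{-1}|_{hD}-|\phi|_D$ is bounded on $G_D$.
\item[(b)] If $D'\nest D$, then $|\phi|_D-|\phi|_{D'}$ is bounded above on $G_{D'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The embedding $\iota$ is isotopic to $\iota_D\circ k$ for some $k\in M(F_D)$. Conjugation by $k$ changes lengths by a bounded amount. For the last assertion, apply this to $h\circ\iota_D$, and then to $h^{-1}\circ\iota_{hD}$.

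(b) We may assume $D'\ne D$. Then $\iota_{D'}$ is isotopic to $\iota_D\circ k\circ\iota_E\circ k'$, where $E\in\D_{F_D}$, $k\in M(F_D)$ and $k'\in M(F_{D'})$. So a lift $u\in P(F_{D'})$ of $\phi$ gives the lift $k\,(\iota_E)_*(k'uk'^{-1})\,k^{-1}\in P(F_D)$. Its middle factor is a single letter, so its length is at most $|u|$ plus a constant.
\end{proof}

\begin{lemma}\label{Lem:Local}
For each proper domain $D$ there is a constant $C$ such that $d_U(1,\phi)\le C$ for all $\phi\in G_D$ and all non-peripheral domains $U\not\nest D$.
\end{lemma}

\begin{proof}
Take the components of $\partial D$, together with finitely many curves filling each complementary component of positive complexity. These curves are fixed by $G_D$, and one of them, say $\eta$, cuts $U$. Then $d_U(1,\phi)\le d_U(\mu,\eta)+d_{\phi^{-1}U}(\eta,\mu)$, which is bounded by Theorem~\ref{Thm:Facts}(a).
\end{proof}

The case $U=F$ shows that a letter moves $\alpha$ a distance at most $L$, where $L$ does not depend on $w_F$.

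\begin{lemma}\label{Lem:Window}
Assume Theorem~\ref{Thm:Count} for $F$. For each $c$ there is an $N$ such that every word of excess at most $c$ satisfies the following.
\begin{enumerate}
\item[(a)] We have $\back_F\le N$ on every ordered triple of vertices.
\item[(b)] For each proper non-peripheral domain $U$, the word is a concatenation $W_1W_2W_3$ in which $W_2$ has at most $N$ letters, and $d_U\le N$ between any two vertices along $W_1$ and between any two vertices along $W_3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Applying Theorem~\ref{Thm:Count} to subwords, we see that the shadows of the vertices form a parametrized quasi-geodesic in $\C(F)$, with constants depending on $c$. The Morse lemma gives (a). Let $R$ exceed the Morse constant by $3$. The vertices whose shadows are within $R$ of $\partial U$ lie along a subword with boundedly many letters. Extend it by one letter at each end, where possible, to get $W_2$. A geodesic between the shadows of two vertices along $W_1$, or along $W_3$, stays at distance at least $2$ from $\partial U$. So Theorem~\ref{Thm:Facts}(b) applies.
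\end{proof}

\section{Horizontal syllables}\label{Sec:Horizontal}

In this section and the next, $F$ is non-annular and Theorem~\ref{Thm:Count} is assumed for all surfaces of smaller complexity. Nothing depends on $w_F$ until we choose it.

\begin{definition}
A \emph{family} is a sequence of factorizations
\[
g=\phi_1\cdots\phi_m\,f,\qquad \phi_i\in G_{D_i},
\]
in which the number $m$, the proper domains $D_i$ and the \emph{tail} $f\in M(F)$ are constant. The $\phi_i$ are the \emph{syllables}, and the \emph{weight} is $\sum|\phi_i|_{D_i}$. The \emph{vertices} are $x_i=\phi_1\cdots\phi_i$, and the \emph{position} of $\phi_i$ is the domain $V_i=x_{i-1}D_i=x_iD_i$.

The syllable $\phi_i$ is \emph{horizontal} if $d_{D_i}(1,\phi_i)\to\infty$. A syllable with a peripheral domain is horizontal by convention.
\end{definition}

A constant factor can always be moved into the tail by conjugating the later syllables. By Lemma~\ref{Lem:Compare}(a) this changes the weight by $O(1)$. It does not change positions, and it changes vertices only by constant factors on the right. In this way a sequence of words with $O(1)$ letters gives a family. Conversely, a family gives a sequence of words with $O(1)$ letters. In both directions the weight changes by $O(1)$.

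\begin{example}
Large weight is not enough for a syllable to leave a trace. Let $D$ and $D'$ overlap, and let $T$ be the Dehn twist about a curve that lies in both. The syllables $T^n\in G_D$ and $T^{-n}\in G_{D'}$ have large weights, but their product is trivial. Neither is horizontal.
\end{example}

We modify families in three ways. Adjacent syllables with disjoint domains can be \emph{swapped}, which changes neither the weight nor the positions. Adjacent syllables with nested domains can be \emph{merged} into one syllable in the larger domain, which increases the weight by at most $O(1)$ by Lemma~\ref{Lem:Compare}(b). The third operation splits a syllable.

\begin{lemma}\label{Lem:Split}
Let $\phi\in G_D$ be a syllable, with $D$ non-annular. Let $W_1W_2W_3$ be an optimal word for a shortest lift of $\phi$ to $P(F_D)$, and suppose that $W_2$ has $O(1)$ letters. Then
\[
\phi=\phi'\,\psi_1\cdots\psi_r\,\phi'',
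\]
where $\phi',\phi''\in G_D$, the $\psi_l$ are syllables with constant domains properly nested in $D$, and the total weight is at most $|\phi|_D+O(1)$. Up to constant factors, $\phi'$ and $\phi''$ have lifts represented by $W_1$ and $W_3$.
\end{lemma}

\begin{proof}
Let $W_i$ represent $u_i\in M(F_D)$. Choose a constant $k$ with $u_1k\in P(F_D)$. Moving generators to the right, write $k^{-1}u_2=\theta_1\cdots\theta_rk'$, where $k'$ is constant and the $\theta_l$ are constant conjugates of the other letters of $W_2$. Then $k'u_3\in P(F_D)$. Push $u_1k$, the $\theta_l$ and $k'u_3$ forward by $\iota_D$, and apply Lemma~\ref{Lem:Compare}(a).
\end{proof}

A family is \emph{reduced} if all its syllables are horizontal, and no sequence of swaps makes two syllables with nested domains adjacent.

\begin{proposition}\label{Prop:Reduce}
After passing to a subsequence, every family can be replaced by a reduced family for the same elements, whose weight is larger by at most $O(1)$.
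\end{proposition}

\begin{proof}
Let $n_k$ be the number of syllables whose domain has complexity $k$. Order the vectors $(n_{\xi(F)-1},\dots,n_0)$ lexicographically. Swaps preserve this vector and a merge decreases it.

Suppose that $\phi\in G_D$ is not horizontal, so that $d_D(1,\phi)=O(1)$ on a subsequence. If $D$ is an annulus, then $\phi$ is constant on a further subsequence and we move it into the tail. Otherwise, by Theorem~\ref{Thm:Count} for $F_D$, an optimal word for a shortest lift of $\phi$ has $O(1)$ letters. Apply Lemma~\ref{Lem:Split} with $W_1$ and $W_3$ empty. Then $\phi'$ and $\phi''$ are constant and we move them into the tail. In both cases the vector decreases. The order is a well-order, so we reach a reduced family after finitely many steps.
\end{proof}

The next theorem says that the progress made by a horizontal syllable is never undone.

\begin{theorem}\label{Thm:Persist}
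Let $\phi_i$ be a syllable of a reduced family for $g$, with $D_i$ non-peripheral. Then
\[
d_{V_i}(1,x_{i-1})=O(1)\qquad\text{and}\qquad d_{V_i}(x_i,g)=O(1).
\]
In particular, $d_{V_i}(1,g)\to\infty$.
\end{theorem}

\begin{proof}
The tail changes all projections by $O(1)$, so we ignore it. A block of consecutive syllables in a reduced family is reduced, and so is its inverse. Hence it suffices to prove that $d_{D_1}(1,\phi_2\cdots\phi_m)=O(1)$ when $D_1$ is non-peripheral. We use induction on $m$.

Let $j\ge2$ be the first index such that $D_j$ is not disjoint from $D_1$. The syllables $\phi_2,\dots,\phi_{j-1}$ preserve $D_1$, and by Lemma~\ref{Lem:Local} each changes the projection to $D_1$ by $O(1)$. This finishes the proof if there is no such $j$. Otherwise it remains to bound $d_{D_1}(\mu,\nu)$, where $\nu=\phi_j\cdots\phi_m\mu$.

Swaps make $\phi_1$ adjacent to $\phi_j$, so $D_1$ and $D_j$ are not nested. Hence they overlap. By induction, $d_{D_j}(\phi_j\mu,\nu)=O(1)$. Since $\phi_j$ is horizontal and $\partial D_1$ is constant, $d_{D_j}(\partial D_1,\nu)\to\infty$. Theorem~\ref{Thm:Facts}(c) gives $d_{D_1}(\partial D_j,\nu)\le M$. Since $\partial D_j$ is constant, $d_{D_1}(\mu,\nu)=O(1)$.
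\end{proof}

\section{Shadow to the curve graph}\label{Sec:Shadow}

\subsection{Balanced time for syllables}

Fix a reduced family $g=\phi_1\cdots\phi_mf$. By Lemma~\ref{Lem:Local}, $d=\ell(g)$ is $O(1)$, so we may assume that it is constant. Choose tight geodesics $v_0=\alpha,\dots,v_d=g\alpha$. For a domain $U$, let $I(U)$ be the interval of indices $j$ such that $v_j$ does not cut $U$. By Theorems~\ref{Thm:Persist} and \ref{Thm:Facts}(b), each $I(V_i)$ is eventually non-empty.

\begin{definition}
The \emph{balanced time} of $\phi_i$ is $t_i=\min I(V_i)$. We may assume that it is constant.
\end{definition}

\begin{lemma}\label{Lem:Sort}
After finitely many swaps, $t_1\le\dots\le t_m$.
\end{lemma}

\begin{proof}
Swaps preserve positions, balanced times and reducedness. So it suffices to show that $t_i>t_{i+1}$ forces $D_i$ and $D_{i+1}$ to be disjoint. They are not nested. Suppose that they overlap, and let $t=t_{i+1}$.

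The multicurves $v_0,\dots,v_t$ all cut $V_i$, so $d_{V_i}(\mu,v_t)=O(1)$. The multicurve $v_t$ is disjoint from $\partial V_{i+1}$, which cuts $V_i$. Moreover
\[
d_{V_i}(\partial V_{i+1},x_i\mu)=d_{D_i}(\partial D_{i+1},\mu)=O(1).
\]
Hence $d_{V_i}(1,x_i)=O(1)$. But $d_{V_i}(1,x_{i-1})=O(1)$ by Theorem~\ref{Thm:Persist}, and $d_{V_i}(x_{i-1},x_i)\to\infty$. This is a contradiction.
\end{proof}

Assume from now on that the family is sorted. For $0\le j\le d+1$, let $y_j$ be the product of the syllables with $t_i<j$. Then $y_0=1$ and $g=y_{d+1}f$.

\begin{lemma}\label{Lem:Near}
On a subsequence, the multicurves $\beta_j=y_j^{-1}v_j$ are constant, for $0\le j\le d$.
\end{lemma}

\begin{proof}
By Theorem~\ref{Thm:Facts}(a), it suffices to bound $d_U(y_j\mu,v_j)$ uniformly over the domains $U$ cut by $v_j$. For $U=F$ this holds because $m$ and $d$ are constant. Let $U$ be proper. By Lemma~\ref{Lem:Local}, $d_U(x_{i-1},x_i)$ is uniformly bounded unless $U\nest V_i$, and in that case $t_i\in I(V_i)\subset I(U)$. The interval $I(U)$ does not contain $j$, so there are two cases.

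If $I(U)$ has no element below $j$, then no syllable with $t_i<j$ has $U\nest V_i$. Hence $d_U(1,y_j)$ is bounded. Also $v_0,\dots,v_j$ all cut $U$, so $d_U(\mu,v_j)$ is bounded.

If $I(U)$ has no element above $j$, the same reasoning bounds $d_U(y_j,g)$ and $d_U(v_j,g\mu)$.
\end{proof}

\subsection{Straightening}

\begin{proposition}\label{Prop:Straight}
There are integers $A$ and $C(n)$, for $n\ge1$, which do not depend on $w_F$ and have the following property. Every word for $g$ with at most $n$ letters can be replaced by a word for $g$ with at most $A(\ell(g)+1)$ letters, whose weight is larger by at most $C(n)$.
\end{proposition}

The point is that $A$ does not depend on $n$.

\begin{proof}
We first define $A$. Choose a representative $\bar\beta$ for each orbit of multicurves, with $\bar\alpha=\alpha$. For each $\beta$, choose $b_\beta\in M(F)$ with $b_\beta\bar\beta=\beta$, taking $b_\alpha=1$. Consecutive terms $\beta,\beta'$ of tight geodesics fall into finitely many orbits of pairs, and $Q(\bar\beta)$ has finite index in $\Stab(\bar\beta)$. So there is a finite set $E\subset M(F)$ such that
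\begin{equation}\label{Eq:Double}
b_\beta^{-1}b_{\beta'}\in Q(\bar\beta)\,E\,Q(\bar\beta')\quad\text{for all such pairs,}\qquad \Stab(\alpha)\subset Q(\alpha)E.
\end{equation}
Each piece of each $\bar\beta$ is a translate of a domain in $\D_F$. So a product $\prod_Rh_R$, with one factor $h_R\in G_R$ for each piece $R$ of $\bar\beta$, is represented by a word with at most $A_0$ letters and with weight at most $\sum|h_R|_R$ plus a constant. Here $A_0$ depends only on the generators and on $\D_F$. Let $A$ be $A_0$ plus the largest number of generators needed to write an element of $E$.

Suppose that $C(n)$ does not exist for some $n$. Take a sequence of words for which the necessary increase in weight tends to infinity. Turn it into a family, reduce it and sort it. This adds at most $O(1)$ to the weight.

Let $h_j=y_j^{-1}y_{j+1}$ be the product of the syllables with $t_i=j$. The multicurve $v_j$ cuts none of their positions. So $\beta_j$ does not cut the domain of the first of them, which therefore fixes $\beta_j$. Continuing in this way, $\beta_j$ cuts none of their domains. Collecting the syllables by pieces of $\beta_j$, we write $h_j\in Q(\beta_j)$ with one factor for each piece. By Lemmas~\ref{Lem:Near} and \ref{Lem:Compare}(b), this costs $O(1)$ in weight.

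Since $h_j$ fixes $\beta_j$, we have $(\beta_j,\beta_{j+1})=y_{j+1}^{-1}(v_j,v_{j+1})$ and $\beta_d=f\alpha$. Set $b_j=b_{\beta_j}$ and $\bar h_j=b_j^{-1}h_jb_j\in Q(\bar\beta_j)$. Then $b_0=1$ and
\[
g=\bar h_0\,(b_0^{-1}b_1)\,\bar h_1\cdots(b_{d-1}^{-1}b_d)\,\bar h_d\,(b_d^{-1}f).
\]
The factors in parentheses are constant, and the last one lies in $\Stab(\alpha)$. Decompose them using \eqref{Eq:Double}, and absorb the constant elements of $Q(\bar\beta_j)$ into $\bar h_j$. We obtain $g=\hat h_0e_0\cdots\hat h_de_d$ with $\hat h_j\in Q(\bar\beta_j)$ and $e_j\in E$. This gives a word with at most $A(d+1)$ letters whose weight exceeds the original one by at most $O(1)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Count}]
Call a word \emph{$n_0$--taut} if every subword with $n\le n_0$ letters, representing an element $h$, satisfies $n\le A(\ell(h)+1)$. The shadow of such a word is an $n_0$--local quasi-geodesic, with constants depending only on $A$ and $L$. By the local-to-global principle in hyperbolic spaces \cite[Chapter 3]{CDP90}, there are $n_0$ and $K_0$ such that every $n_0$--taut word for $g$ has at most $K_0(\ell(g)+1)$ letters.

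Choose an even fee $w_F>C(n_0)$. If a word is not $n_0$--taut, apply Proposition~\ref{Prop:Straight} to an offending subword. This removes between $1$ and $n_0$ letters, and it lowers the cost by at least $w_F-C(n_0)\ge1$. A word of excess at most $c$ becomes $n_0$--taut after at most $c$ such steps. Hence it has at most $K_0(\ell(g)+1)+n_0c$ letters.
\end{proof}

\section{Shadows to subsurfaces}\label{Sec:Sub}

The fees are now fixed, and $F=S$. We call a family for $g$ \emph{efficient} if its weight is at most $|g|+O(1)$. Every family has weight at least $|g|-O(1)$. Hence blocks of an efficient family are efficient, and its vertices are $O(1)$--between its endpoints. The operations of Section~\ref{Sec:Horizontal} preserve efficiency.

\begin{theorem}\label{Thm:Back}
For all $c$ and $T$ there is a $B$ with the following property. Let $z$ be $c$--between $x$ and $y$ in $(\Mod(S),d)$. Let $U$ be a non-annular domain, or an annulus such that $d_V(x,y)\le T$ for every non-annular $V$ having the core of $U$ as a boundary curve. Then $\back_U(x,z,y)\le B$.
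\end{theorem}

\begin{proof}
We prove the non-annular case first and then repeat the argument for annuli, indicating the additions as we go. Concatenate optimal words from $x$ to $z$ and from $z$ to $y$. The result has excess at most $c$, so Lemma~\ref{Lem:Window}(a) settles the case $U=S$.

Suppose that there is a sequence of examples, with $U$ proper, along which $\back_U(x,z,y)\to\infty$. Apply Lemma~\ref{Lem:Window}(b). Then $z$ must be a vertex along $W_2$, and the backtracking at $z$ between the endpoints of $W_2$ also tends to infinity. Translate so that $W_2$ starts at the identity, and turn it into a family. This family is efficient, and one of its vertices is within $O(1)$ of $z$. Its vertices, and those of any efficient modification, are $O(1)$--between $x$ and $y$. So when $U$ is an annulus, the non-annular case gives
\begin{equation}\label{Eq:Adjacent}
d_V(x',x'')=O(1)
\end{equation}
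for any two such vertices $x',x''$ and any non-annular $V$ having the core of $U$ as a boundary curve.

\medskip\noindent\textbf{Step 1.} \emph{We may assume that each syllable either has position $U$, or satisfies $d_U(x_{i-1},x_i)=O(1)$.}

If $U\not\nest V_i$, the second alternative holds by Lemma~\ref{Lem:Local}. Suppose that $U$ is properly nested in $V_i$, and take an optimal word for a shortest lift of $\phi_i$.

If $U$ is not peripheral in $V_i$, decompose this word by Lemma~\ref{Lem:Window}(b), applied in $F_{D_i}$ to the domain corresponding to $U$. Then split $\phi_i$ by Lemma~\ref{Lem:Split}. The marking $\mu$ and the image of the base marking of $F_{D_i}$ have uniformly close projections to all non-peripheral domains of $D_i$. Hence $\phi'$ and $\phi''$ satisfy the second alternative.

If $U$ is peripheral in $V_i$, then the word has $O(1)$ letters, by \eqref{Eq:Adjacent} and Theorem~\ref{Thm:Count}. We split with $W_1$ and $W_3$ empty, so that $\phi'$ and $\phi''$ are constant.

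In both cases the other new syllables have smaller complexity. We treat them in the same way, and the process ends.

\medskip
Call a syllable \emph{active} if its position is $U$. Between active syllables, the projection to $U$ changes by $O(1)$. So there is at least one active syllable. Let $D$ be the domain of the first one.

\medskip\noindent\textbf{Step 2.} \emph{We may assume that, from the first active syllable to the last, every domain is $\nest D$ or disjoint from $D$.}

Let $\phi_i$ and $\phi_{i'}$ be consecutive active syllables, with $D_i=D$. The product $h=\phi_{i+1}\cdots\phi_{i'-1}$ satisfies $hD_{i'}=D$. By Proposition~\ref{Prop:Reduce}, write it as a reduced family $h=\psi_1\cdots\psi_rf$. If $V$ is the position of $\psi_l$ in this family, then $d_V(1,h)\to\infty$ by Theorem~\ref{Thm:Persist}. If $\partial D=h\,\partial D_{i'}$ were to cut $V$, we would have
\[
d_V(1,h)\le d_V(\mu,\partial D)+d_{h^{-1}V}(\partial D_{i'},\mu)=O(1).
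\]
So $\partial D$ does not cut $V$. If $D$ is an annulus, then \eqref{Eq:Adjacent} shows in addition that $V$ is not a non-annular domain with $D$ along its boundary. Therefore $V\nest D$, or $V$ is disjoint from $D$.

By induction on $l$, each $\psi_l$ preserves $D$, and the same dichotomy holds for its domain. It follows that $fD_{i'}=D$. After we move $f$ into the tail, the syllable $\phi_{i'}$ has domain $D$. Now repeat with the next pair of active syllables.

\medskip\noindent\textbf{Step 3.} Consider the block from the first active syllable to the last. Let $\theta_1,\dots,\theta_q$ be its syllables with domain $\nest D$, regarded as elements of $G_D$. The other syllables commute with $G_D$, so we can move the $\theta_l$ together and merge them. Efficiency then gives
\[
\sum_l|\theta_l|_D\le|\theta_1\cdots\theta_q|_D+O(1).
\]
If $D$ is non-annular, concatenate optimal words for shortest lifts of the $\theta_l$. The resulting word in $F_D$ has excess $O(1)$, and Lemma~\ref{Lem:Window}(a) gives
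\begin{equation}\label{Eq:Back}
\back_D(1,\ \theta_1\cdots\theta_l,\ \theta_1\cdots\theta_q)=O(1)\qquad\text{for all } l.
\end{equation}
If $D$ is an annulus, then $d_D(1,\theta)=|\theta|_D+O(1)$ for $\theta\in G_D$, and \eqref{Eq:Back} is immediate.

By Lemma~\ref{Lem:Local}, the other syllables of the block change the projection to $D$ by $O(1)$. Let $x_*$ be the first vertex of the block. By Step~1, the projections of $x$, $z$ and $y$ to $U=x_*D$ are within $O(1)$ of those of $x_*$, of some $x_*\theta_1\cdots\theta_l$, and of $x_*\theta_1\cdots\theta_q$. So \eqref{Eq:Back} contradicts the choice of the sequence.
\end{proof}

\section{Generating sets}\label{Sec:Cayley}

It remains to pass from $d$ to a word metric. Approximating $d$ by a word metric would introduce a multiplicative error, which destroys the relation of being $c$--between. We will preserve that relation instead. Let $G$ be a subgroup of finite index in $\Mod(S)$.

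\begin{theorem}\label{Thm:Transfer}
Every finite subset of $G\setminus\{1\}$ is contained in a finite generating set $\A$ for which there is a constant $c$ with the following property. Every vertex of a geodesic of $\Cay(G,\A)$ from $x$ to $y$ is $c$--between $x$ and $y$ for the metric $d$.
\end{theorem}

\subsection{A graph model}

We realize $d$ by a graph $\Gamma_F$, by induction on complexity. For an annulus, $\Gamma_F$ is a line with vertex set $P(F)$. For non-annular $F$, start with the set $M(F)$. For each $g\in M(F)$ and each generator $b$, add a path of length $w_F$ from $g$ to $gb$. For $D\in\D_F$, the group $G_D$ acts freely on $\Gamma_D=\Gamma_{F_D}/\ker(\iota_D)_*$. Let $*$ be the image of the identity in $\Gamma_D$. Add the graph $M(F)\times_{G_D}\Gamma_D$, which consists of one copy of $\Gamma_D$ for each coset of $G_D$, and join each $g$ to $[g,*]$ by a path of length $w_F/2$.

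The graph $\Gamma_F$ is connected and locally finite, and $M(F)$ acts freely on it with finitely many orbits of vertices. A path between elements of $M(F)$ is a sequence of generator paths and excursions into copies of the $\Gamma_D$. Hence the path metric extends $d$. Set $\Gamma=\Gamma_S$. Every vertex of $\Gamma$ is uniformly close to an element of $G$, so Theorem~\ref{Thm:Back} applies along paths of bounded excess in $\Gamma$.

\subsection{A free subgroup}

By \cite[Theorem 2.24 and Proposition 4.33]{DGO17}, the group $G$ has a maximal finite normal subgroup $K_G$ and a hyperbolically embedded subgroup $H\times K_G$, with $H$ free of rank two, and this subgroup is almost malnormal. By \cite{Sis16}, quasi-geodesics with endpoints in $H$ stay near $H$. So $H$ is stable, and hence convex cocompact \cite{DT15}. Thus $h\mapsto h\alpha$ is a quasi-isometric embedding in $\C(S)$, and $d_U$ is bounded on $H\times H$, uniformly over proper domains $U$ \cite{KL08,DT15}.

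Identify $H$ with the vertex set of its Cayley tree. For $x\in G$, choose $p(x)\in H$ so that $p(x)\alpha$ is a point of $H\alpha$ nearest to $x\alpha$, with $p(h)=h$ for $h\in H$. Extend $p$ to the vertices of $\Gamma$ using nearby elements of $G$. The map $p$ is coarsely Lipschitz.

\begin{lemma}\label{Lem:Bottleneck}
For each $R$ there is a $C$ such that the following hold.
\begin{enumerate}
\item[(a)] If $p(x)$ and $p(y)$ are at least $C$ apart in the tree, then every path in $\Gamma$ from $x$ to $y$ of excess at most $R$ passes within $C$ of each vertex of $[p(x),p(y)]$.
\item[(b)] If $g\in G\setminus HK_G$, then $p(gH)$ has diameter at most $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We may assume $x,y\in G$. After enlarging $C$, it suffices to treat a vertex $h\in[p(x),p(y)]$ that is far from both ends. Then $h\alpha$ is far from the geodesics $[x\alpha,p(x)\alpha]$ and $[y\alpha,p(y)\alpha]$, so by hyperbolicity it is uniformly close to $[x\alpha,y\alpha]$. By Theorem~\ref{Thm:Back} for $U=S$, the path passes near an element $z\in G$ with $z\alpha$ within a distance $r=r(R)$ of $h\alpha$.

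Let $U$ be a proper domain. If $\partial U$ is more than $r+2$ from $h\alpha$, then $d_U(z,h)$ is bounded by Theorem~\ref{Thm:Facts}(b). If $\partial U$ is within $r+4$ of $h\alpha$, then the same theorem bounds $d_U(x,p(x))$ and $d_U(y,p(y))$, provided that $h$ is far enough from the ends. This bounds $d_U(x,h)$ and $d_U(y,h)$, and hence $d_U(x,y)$. Consequently Theorem~\ref{Thm:Back} applies to every $U$ with $\partial U$ within $r+2$ of $h\alpha$, including annuli, and it bounds $d_U(x,z)$. So $d_U(z,h)$ is bounded for all $U$, and Theorem~\ref{Thm:Facts}(a) bounds $d(z,h)$.

(b) Let $x,y\in gH$. A geodesic from $x$ to $y$ stays near $gH$. If $p(x)$ and $p(y)$ are far apart, then by (a) many elements $h\in H$ satisfy $hs\in gH$, with $s$ in a fixed finite set. Two of them, $h\ne h'$, have the same $s$. Then $h'h^{-1}$ is an element of infinite order in $H\cap gHg^{-1}$, contradicting almost malnormality.
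\end{proof}

\subsection{Gluing the orbits}

\begin{proof}[Proof of Theorem~\ref{Thm:Transfer}]
Let $R\ge1$ bound the $d$--lengths of the given elements. The group $K_G$ moves every vertex of $\Gamma$ a bounded distance. So $\bar\Gamma=\Gamma/K_G$ has the same metric up to an additive error, and $\bar G=G/K_G$ acts freely on it. We regard $H$ as a subgroup of $\bar G$. Lemma~\ref{Lem:Bottleneck} holds in $\bar\Gamma$, with (b) valid for $g\notin H$. Until $N$ is fixed below, $O(1)$ denotes a bound independent of $N$.

\medskip\noindent\textbf{Construction.} Let $e_1=1,e_2,\dots,e_r$ represent the $\bar G$--orbits of vertices. Take $C$ as in Lemma~\ref{Lem:Bottleneck}, and at least the distance from $1$ to each $e_i$. Let $\Lambda$ be a bi-Lipschitz constant between $d$ and the tree metric on $H$. Set $\kappa=1/(3\Lambda^2)$ and $\lambda=\kappa/100$.

For large $N$, choose reduced words $t_2,\dots,t_r\in H$ of length $N$ such that no word of length $\lfloor\lambda N\rfloor$ occurs twice in the words $t_i^{\pm1}$. Random words have this property. Let $t_1=1$. For $i\ne j$, the segment $[t_i,t_j]$ has length at least $N$. It lies in $[1,t_i]\cup[1,t_j]$, so it meets any $h[t_k,t_l]$ with $h\ne1$ in a segment of length at most $4\lambda N$.

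The \emph{cluster} of $g\in\bar G$ is the set $\{gt_ie_i : 1\le i\le r\}$. The clusters partition the vertices of $\bar\Gamma$. Collapsing each cluster to a point gives a Cayley graph $\Gamma_0$ of $\bar G$ for a finite generating set. Its metric $d_0$ satisfies $d_0\le d$. Let $\A$ be the set of non-trivial elements of $G$ whose images have $d_0$--length at most $R$. It contains the given set.

Consider a geodesic of $\Cay(G,\A)$ from $x$ to $y$ with $n\ge2$ edges, and a vertex $z$ on it. Then $d_0(x,y)>(n-1)R$, so $z$ is $R$--between $x$ and $y$ for $d_0$. Concatenate $d_0$--geodesics from $x$ to $z$ and from $z$ to $y$, and erase the loop, if there is one. We get an embedded path in $\Gamma_0$ of excess at most $R$ that passes within $R$ of $z$. Lifting its edges to $\bar\Gamma$, we write it as
\[
q_0\,\tau_1\,q_1\cdots\tau_m\,q_m.
\]
Here $q_i$ is a path in $\bar\Gamma$ from $b_i$ to $a_{i+1}$ of excess at most $R$, and $\tau_i$ is a \emph{jump} from $a_i$ to a different vertex $b_i$ of the same cluster. The jumps lie in distinct clusters. Put $x'=b_0$ and $y'=a_{m+1}$. Once $N$ is fixed, clusters have bounded diameter. So it suffices to show that every vertex of every $q_i$ is $c$--between $x'$ and $y'$ in $\bar\Gamma$, for a uniform $c$.

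\medskip\noindent\textbf{Projections to jumps.} Identify a jump $\tau$ from $gt_ie_i$ to $gt_je_j$ with the segment $g[t_i,t_j]$. For a vertex $v$, let $p_\tau(v)$ be the point of this segment nearest to $g\,p(g^{-1}v)$ in the tree on $gH$. Let $d_\tau$ be the diameter, in that tree, of the union of the projections. Lemma~\ref{Lem:Bottleneck}(a) holds with $p_\tau$ in place of $p$. Let $\tau$ and $\tau'$ be jumps in distinct clusters. By Lemma~\ref{Lem:Bottleneck}(b) and the choice of the $t_i$, the $2C$--neighborhood of $\tau'$ has projection to $\tau$ of diameter at most
\[
\theta=4\lambda N+O(1),\qquad \theta\ge C.
\]
We claim that, for every vertex $v$,
\begin{equation}\label{Eq:Behrstock}
\min\{d_\tau(v,\tau'),\ d_{\tau'}(v,\tau)\}\le2\theta.
\end{equation}
Suppose not. A geodesic from $v$ to $p_{\tau'}(v)$ then contains a point $u$ within $C$ of $p_\tau(v)$. Since $d_{\tau'}(v,u)>\theta$, the part of this geodesic from $v$ to $u$ already passes within $C$ of the endpoint $p_{\tau'}(v)$. So $u$ is within $C$ of that endpoint, and $p_\tau(v)$ is within $2C$ of $\tau'$. Then $d_\tau(v,\tau')\le\theta$, a contradiction.

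\medskip\noindent\textbf{Jumps are not undone.} Let $u=p_{\tau_i}(b_{i-1})$ and $v=p_{\tau_i}(a_{i+1})$. The path $q_{i-1}$ passes within $O(1)$ of $u$. Indeed, either Lemma~\ref{Lem:Bottleneck}(a) applies, or $u$ is within $O(1)$ of $a_i$. Likewise $q_i$ passes within $O(1)$ of $v$. Compare the part of our path between these two passages with a geodesic of $\bar\Gamma$. Since the excess is at most $R$,
\[
d(u,a_i)+d(b_i,v)\le d(u,v)+O(1).
\]
Hence $2d(u,v)\ge d(a_i,b_i)-O(1)\ge N/\Lambda-O(1)$. We now fix $N$ so large that this implies
\[
d_{\tau_i}(b_{i-1},a_{i+1})\ge\kappa N\ge20\theta.
\]

We show by induction that $d_{\tau_i}(x',b_{i-1})\le3\theta$. This is trivial for $i=1$. If it holds for $i$, then $d_{\tau_i}(x',\tau_{i+1})\ge16\theta$. So \eqref{Eq:Behrstock} gives $d_{\tau_{i+1}}(x',\tau_i)\le2\theta$, and hence $d_{\tau_{i+1}}(x',b_i)\le3\theta$. Symmetrically, $d_{\tau_i}(a_{i+1},y')\le3\theta$. Therefore $d_{\tau_i}(x',y')\ge14\theta$, and a geodesic of $\bar\Gamma$ from $x'$ to $y'$ passes within $C$ of $\tau_i$.

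It follows that $a_i$ and $b_i$ are $c_0$--between $x'$ and $y'$, where $c_0$ depends on $N$ but not on the path. Applying this to an initial subpath, we see also that $b_i$ is $c_0$--between $x'$ and $a_{i+1}$. So, for a vertex $z'$ of $q_i$,
\begin{align*}
d(x',z')+d(z',y')&\le d(x',b_i)+d(b_i,a_{i+1})+R+d(a_{i+1},y')\\
&\le d(x',y')+2c_0+R.\qedhere
\end{align*}
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorems~\ref{Thm:Main} and \ref{Thm:Sub}]
Take $\A$ from Theorem~\ref{Thm:Transfer}, and let $z_0,\dots,z_n$ be a geodesic. By Theorem~\ref{Thm:Facts}(a), $d_U(z_j,z_{j+1})$ is bounded uniformly in $U$. For $i\le j$, the vertex $z_i$ is $c$--between $z_0$ and $z_j$. So Theorem~\ref{Thm:Back} bounds $\back_U(z_0,z_i,z_j)$ for every non-annular $U$, including $U=S$. Now apply Lemma~\ref{Lem:Reparam}.

For an annulus as in Theorem~\ref{Thm:Sub}(2), the non-annular case bounds $d_V(z_0,z_j)$ by $T$ plus a constant, for each of the adjacent domains $V$. So the same argument applies.
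\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:Convex}]
Let $z$ lie on a geodesic from $x$ to $y$. First suppose that $x,y\in\Stab(\sigma)$. If $\sigma$ cuts $U$, then $d_U(x\mu,\sigma)$ and $d_U(y\mu,\sigma)$ are uniformly bounded. If $U$ is an annulus cut by $\sigma$, then $\sigma$ also cuts every domain with $U$ along its boundary. So Theorems~\ref{Thm:Transfer} and \ref{Thm:Back} bound $d_U(z\mu,\sigma)$ for all $U$ cut by $\sigma$. By Theorem~\ref{Thm:Facts}(a), $z^{-1}\sigma$ lies in a finite set. Hence $z$ is within bounded distance of $\Stab(\sigma)$.

Next suppose that $x,y\in G_D$, and let $\sigma=\partial D$. By the first part, $z$ is within bounded distance of some $h\in Q(\sigma)$. Lemma~\ref{Lem:Local} and Theorem~\ref{Thm:Back} bound $d_U(1,h)$ for all $U\not\nest D$, since the domains adjacent to such an annulus are not nested in $D$ either.

Write $h=h_1h_2$, where $h_1\in G_D$ and $h_2$ is a product over the other pieces of $\sigma$. Moving twists about $\sigma$ into $h_1$, we may assume that $d_U(1,h_2)$ is bounded for the annuli around $\sigma$. For the other $U\nest D$ it is bounded by Lemma~\ref{Lem:Local}. For $U\not\nest D$ it equals $d_{h_1U}(h_1,h)$, which is bounded as well. So $h_2$ lies in a finite set, and $z$ is within bounded distance of $G_D$.

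Finally, $L$ has finite index in $\Stab(\sigma)$ or in $G_D$. The only other connected subsurfaces to consider are $S$ itself and spheres with three holes or punctures. In the latter case $L$ is commensurable with the group of twists about the boundary, and the same argument applies with this group in place of $G_D$.
\end{proof}

\end{document}
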